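\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\per}{\operatorname{per}}
\newcommand{\mc}{\mathcal}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{The exponential rate of anticoncentration of the permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an $n\times n$ random real matrix with independent entries, none of which takes any one value with probability more than $p<1$. Hunter, Kwan and Sauermann showed that $\sup_z\Pr[\per(A)=z]\le\exp(-c_pn)$ for some small $c_p>0$. We improve this to $(\sqrt p+o(1))^n$, which gives $2^{-n/2+o(n)}$ for random sign matrices. We also obtain the optimal bound $(p+o(1))^n$ in two situations: for arbitrary entry distributions when $p$ exceeds an absolute constant $p_0<1$, and for all $p$ when the entries have nonnegative characteristic functions.
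\end{abstract}

\maketitle

\section{Introduction}

The \emph{permanent} of an $n\times n$ matrix $A=(a_{ij})$ is
\[
\per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i\sigma(i)}.
\]
It differs from the determinant only by the absence of signs, but its distribution for a random matrix is far less well understood. Let $A_n$ have independent uniform $\pm1$ entries. The first exponential bound on $\Pr[\det(A_n)=0]$ was the bound $0.999^n$ of Kahn, Koml\'os and Szemer\'edi~\cite{KKS}. The base was lowered to $3/4+o(1)$ by Tao and Vu~\cite{TV07}, to $1/\sqrt2+o(1)$ by Bourgain, Vu and Wood~\cite{BVW}, and to the correct value $1/2+o(1)$ by Tikhomirov~\cite{Tik}. See \cite{JSS,HSW} for more precise results.

All these arguments use the kernel of a singular matrix, for which the permanent offers no substitute. Vu~\cite{Vu} conjectured that $\Pr[\per(A_n)=0]$ is super-exponentially small, but for many years the best bound was $n^{-c}$, due to Tao and Vu~\cite{TV09}. In 2025, Hunter, Kwan and Sauermann~\cite{HKS} proved a bound of the form $\exp(-cn)$. (They did not optimise $c$; their choice of parameters gives $c<0.01$.) There has since been progress on the typical size of the permanent~\cite{Chen}, on Gaussian matrices~\cite{KL} and on finite fields~\cite{HKS2}, but as far as we know their bound has not been improved. We show that the permanent satisfies the Bourgain--Vu--Wood bound.

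\begin{theorem}\label{thm:signs}
If $A_n$ is uniformly distributed on $\{-1,1\}^{n\times n}$, then
\[
\sup_{z\in\R}\Pr[\per(A_n)=z]\le\bigl(1/\sqrt2+o(1)\bigr)^n.
\]
\end{theorem}

\subsection{General entry distributions}
For a random variable $X$ with an independent copy $X'$, put
\[
Q[X]=\sup_x\Pr[X=x],\qquad \rho[X]=\Pr[X=X']\le Q[X].
\]
The main theorem of \cite{HKS} says that $Q[\per(A)]\le\exp(-c_pn)$ whenever the entries of $A$ are independent and satisfy $Q[a_{ij}]\le p<1$. A row may vanish with probability $p^n$, so $c_p$ cannot exceed $\log(1/p)$. Our first general result comes within a factor of two of this limit for every $p$.

\begin{theorem}\label{thm:general}
Fix $0<\rho<1$. If $A\in\R^{n\times n}$ has independent entries with $\rho[a_{ij}]\le\rho$, then
\[
Q[\per(A)]\le(\sqrt\rho+o(1))^n.
\]
In particular, if $Q[a_{ij}]\le p$ for a fixed $0<p<1$, then $Q[\per(A)]\le(\sqrt p+o(1))^n$.
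\end{theorem}

Theorem~\ref{thm:signs} is the case $\rho=1/2$. When $p$ is large enough, we find the exact rate.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $p_0<1$ with the following property. Fix $p_0\le p<1$. If $A\in\R^{n\times n}$ has independent entries with $Q[a_{ij}]\le p$, then
\[
Q[\per(A)]\le(p+o(1))^n.
\]
\end{theorem}

For $p=1-\varepsilon$ with $\varepsilon$ small, the true exponent is therefore about $\varepsilon$. The constant produced in \cite{HKS} is less than $\prod_{s\ge1}(1-p^s)=\exp(-\Omega(1/\varepsilon))$.

We can remove the restriction on $p$ for a natural class of distributions. Call a random variable $X$ \emph{positive definite} if its characteristic function $\varphi_X(\theta)=\E e^{\mathrm i\theta X}$ is nonnegative. Examples include differences of two i.i.d.\ variables, and symmetric variables that vanish with probability at least $1/2$.

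\begin{theorem}\label{thm:pd-simple}
Fix $0<p<1$. If $A\in\R^{n\times n}$ has independent positive definite entries with $\Pr[a_{ij}=0]\le p$, then $Q[\per(A)]\le(p+o(1))^n$.
\end{theorem}

For instance, if the entries equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$, then $\Pr[\per(A)=0]=(1/2+o(1))^n$.

Apart from signs, our proofs apply without change to the determinant. For the determinant, bounds like those in Theorems~\ref{thm:general} and~\ref{thm:pd-simple} were proved in \cite{BVW} when all entries take values in a common structured set, such as a set of bounded size. We need no assumption on the values.

\subsection{Proof ideas}
The argument of \cite{HKS} repeatedly replaces a row by a sparser one, gaining a constant factor each time. A larger gain requires a sparser row, and a sparser row is more likely to be zero. This trade-off limits the exponent, and we get around it in two different ways.

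For positive definite entries we \emph{merge} rows. After exposing a column, we may erase all but two of its entries, since this only makes the permanent more likely to vanish. The permanent is then proportional to $Y+\lambda Y'$, where $Y$ and $Y'$ are smaller permanents and $\lambda$ is a random ratio, which we can arrange to be very anticoncentrated. The Szemer\'edi--Trotter theorem shows that either we gain a power of $n$, or $Y$ and $Y'$ \emph{both} vanish. After only $o(n)$ merges, either the total gain is super-exponential, or so many permanents must vanish simultaneously that a direct argument applies (Proposition~\ref{prop:cover} and Lemma~\ref{lem:end}). Every row and column keeps almost all of its entries, so nothing is lost in the exponent.

For $p$ near $1$ we follow the recursion of \cite{HKS} more closely, including its use of deterministic rows. We thin a row in blocks, which makes it much less likely to vanish. When thinning gives no gain we delete the row, and eventually appeal to Proposition~\ref{prop:cover} again.

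Several ingredients have precedents. Comparison with nonnegative characteristic functions goes back to Hal\'asz~\cite{Hal} and to \cite{KKS}, and obtaining a square root from $|\varphi|^2$ is an idea of \cite{BVW}. Concentrating randomness on one coordinate of a row, in Lemma~\ref{lem:merge}, was suggested by the Gaussian compression argument of Koehler and Leung~\cite{KL}. Our use of incidence geometry is in the spirit of Elekes~\cite{Ele}. Growing nonzero minors one line at a time comes from \cite{TV09,HKS}, and Lemma~\ref{lem:exchange} is related to the families of minors with disjoint complements in \cite{HKS2}.

\subsection{Further directions}
We expect Theorem~\ref{thm:sharp} to hold for all $p$. Our $p_0$ is very close to $1$, and we have not computed it. Vu's conjecture remains open. The bounds of Theorems~\ref{thm:general} and~\ref{thm:sharp} are unaffected by shifting the entries, so they cannot distinguish sign matrices from $0/1$ matrices, for which super-exponential decay is false.

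\subsection{Notation}
A \emph{line} is a row or a column. A \emph{minor} is a pair $(I,J)$ consisting of a set of rows and a set of columns of the same size. We write $\per(I,J)$ for the permanent of the corresponding submatrix, and call the minor \emph{nonzero} if $\per(I,J)\ne0$. The empty minor is nonzero. We abbreviate $I\cup\{i\}$ to $I+i$.

Asymptotics are as $n\to\infty$, and $n$ is always assumed large. Error terms may depend on the fixed parameters $p,\rho,\eta$, but not otherwise on the entry distributions. A quantity is \emph{negligible} if it is $\exp(-\omega(n))$.

\section{Reduction to positive definite entries}

We will prove a version of Theorem~\ref{thm:pd-simple} that allows a different bound for each entry.

\begin{theorem}\label{thm:pd}
Fix $\eta>0$. Let $B\in\R^{n\times n}$ have independent positive definite entries with $\Pr[b_{ij}=0]\le p_{ij}$, where $p_{ij}\in[\eta,1-\eta]$. Let $\pi$ be the largest product of the $p_{ij}$ along a line. Then $Q[\per(B)]\le e^{o(n)}\pi$.
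\end{theorem}

Positive definiteness is preserved by scalar multiples, independent sums and mixtures. For every real random variable $X$, Fubini's theorem and dominated convergence give
\begin{equation}\label{eq:inversion}
\Pr[X=x]=\lim_{T\to\infty}\frac1{2T}\int_{-T}^Te^{-\mathrm i\theta x}\varphi_X(\theta)\,d\theta.
\end{equation}
Suppose that $X$ is positive definite, and let $f(x)=\Pr[X=x]$. Applying the triangle inequality and the Cauchy--Schwarz inequality to \eqref{eq:inversion}, we get
\begin{equation}\label{eq:pd}
Q[X]=f(0),\qquad\Bigl(\sum_{x\in D}f(x)\Bigr)^2\le f(0)\sum_{x,x'\in D}f(x-x')\quad\text{for all finite }D\subseteq\R.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:general} given Theorem~\ref{thm:pd}]
Fix $0<\delta<1-\rho$, and let $a_{ij}'$ be an independent copy of $a_{ij}$. Let $b_{ij}^0$ equal $a_{ij}-a_{ij}'$ with probability $\delta$, and $0$ otherwise. Define $b_{ij}^1$ in the same way with $1-\delta$ in place of $\delta$. These variables are positive definite, and
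\[
\Pr[b^0_{ij}=0]\le1-\delta(1-\rho),\qquad\Pr[b^1_{ij}=0]\le\rho+\delta.
\]
With $s=|\varphi_{a_{ij}}|^2$, their characteristic functions are $1-\delta+\delta s\ge s^\delta$ and $\delta+(1-\delta)s\ge s^{1-\delta}$. Hence
\begin{equation}\label{eq:major}
|\varphi_{a_{ij}}|\le\bigl(\varphi_{b_{ij}^0}\,\varphi_{b_{ij}^1}\bigr)^{1/2}.
\end{equation}

Let $M$ be any matrix with independent entries whose $i$-th row is that of $A$. For $\sigma\in\{0,1\}^n$, obtain $M^\sigma$ by replacing this row with independent entries $b_{ij}^{\sigma_j}$. Given the other rows, the permanent is a linear form in row $i$. We apply \eqref{eq:inversion} and \eqref{eq:major}, and use Cauchy--Schwarz first in $\theta$ and then over the other rows. This gives
\[
Q[\per(M)]\le Q[\per(M^\sigma)]^{1/2}\,Q[\per(M^{\mathbf 1-\sigma})]^{1/2}.
\]
So $Q[\per(M)]$ is at most the geometric mean of $Q[\per(M^\sigma)]$ over all $\sigma$. Treating the rows in turn, we find that $Q[\per(A)]$ is at most the geometric mean of $Q[\per(B^\sigma)]$ over $\sigma\in\{0,1\}^{n\times n}$, where $B^\sigma=(b_{ij}^{\sigma_{ij}})$.

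For a $1-o(1)$ fraction of these $\sigma$, every line has at least $n/2-n^{2/3}$ ones, and then Theorem~\ref{thm:pd} gives $Q[\per(B^\sigma)]\le e^{o(n)}(\rho+\delta)^{n/2}$. The remaining factors are at most $1$. Thus $Q[\per(A)]\le e^{o(n)}(\rho+\delta)^{n/2}$, and $\delta$ was arbitrary.
\end{proof}

\section{Anticoncentration inequalities}

We use two results without proof. The first is a form of Kesten's inequality~\cite{Kes}.

\begin{theorem}[{\cite[Corollary 3.3]{HKS}}]\label{thm:kesten}
There is an absolute constant $C$ such that the following is true for $0<q<1$. If $X_1,\dots,X_N$ are independent and $\rho[X_i]\le q$ for at least $k\ge2$ indices $i$, then
\[
Q[X_1+\dots+X_N]\le Cq/\sqrt{(1-q)k}.
\]
\end{theorem}

Since $\rho[X_i]\le Q[X_i]$, the conclusion also holds when $Q[X_i]\le q$ for at least $k$ indices.

\begin{theorem}[Szemer\'edi--Trotter~\cite{ST}]\label{thm:ST}
Given at most $P$ points in $\R^2$ and $\kappa\ge2$, the number of straight lines containing at least $\kappa$ of the points is $O(P^2/\kappa^3+P/\kappa)$.
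\end{theorem}

The next inequality is the source of the gain in each merge.

\begin{lemma}\label{lem:dilate}
Let $Y,Y',\lambda$ be independent, with $Y$ and $Y'$ positive definite. Then, with an absolute implied constant,
\[
\Pr[Y+\lambda Y'=0]\le\Pr[Y=Y'=0]+O\bigl(Q[\lambda]^{1/45}\bigr)\bigl(\Pr[Y=0]+\Pr[Y'=0]\bigr).
\]
\end{lemma}

\begin{proof}
Let $f(x)=\Pr[Y=x]$, $g(y)=\Pr[Y'=y]$ and $q=\max(f(0),g(0))$, so that $f,g\le q$. We may assume $q>0$, since the left-hand side is at most $q$. Put
\[
R(t)=\Pr[Y+tY'=0,\ Y'\ne0]\le q.
\]
Given $0<\gamma\le1$, call $t\ne0$ \emph{popular} if $R(t)\ge\gamma q$. We show that there are $O(\gamma^{-44})$ popular values. Then $\E R(\lambda)\le\gamma q+O(\gamma^{-44})Q[\lambda]q$, and the lemma follows by taking $\gamma=Q[\lambda]^{1/45}$ (or $\gamma\to0$ if $Q[\lambda]=0$).

The sets $S=\{x:f(x)\ge\gamma q/4\}$ and $S'=\{y:g(y)\ge\gamma q/4\}$ have size at most $N=4/(\gamma q)$. Let $t$ be popular, and let $D=(S\cap(-tS'))\setminus\{0\}$. In the sum $R(t)=\sum_{x\ne0}f(x)g(-x/t)$, the terms with $x\notin D$ contribute at most $\gamma q/2$, and every term is at most $q^2$. So $|D|\ge\gamma/(2q)=\gamma^2N/8$.

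Let $r(s)$ count the pairs $(x,x')\in D^2$ with $x-x'=s$. By \eqref{eq:pd}, Cauchy--Schwarz and $\sum_sf(s)^2\le q$,
\[
(|D|\gamma q/4)^2\le q\sum_sf(s)r(s)\le q^{3/2}\Bigl(\sum_sr(s)^2\Bigr)^{1/2}.
\]
Hence $\sum_sr(s)^2\ge2\kappa N^2$, where $\kappa=2^{-19}\gamma^{11}N$. As $\sum_sr(s)\le N^2$ and $r(s)\le N$, at least $\kappa$ values of $s$ have $r(s)\ge\kappa$. For each of them, the straight line $x+ty=s$ contains at least $\kappa$ points of $S\times S'$.

Different pairs $(t,s)$ give different lines. If $\kappa\ge2$, then Theorem~\ref{thm:ST} and $\kappa\le N$ show that there are $O(N^4/\kappa^4)=O(\gamma^{-44})$ popular values. If $\kappa<2$, then $N=O(\gamma^{-11})$. Every popular $t$ equals $-x/y$ for some $(x,y)\in S\times S'$, so there are at most $N^2=O(\gamma^{-22})$ of them.
\end{proof}

\section{Nonzero minors containing prescribed lines}

In this section, matrices have independent entries and at most $n$ rows and $n$ columns. Positive definiteness is not assumed. For the rest of the paper, let
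\[
m=2\bigl\lceil n/(\log n)^{1/4}\bigr\rceil.
\]
We show that $m$ surplus columns suffice to find a nonzero minor with essentially optimal probability.

\begin{proposition}\label{prop:cover}
Fix $\eta>0$. Suppose the rows of a matrix are partitioned as $I_0\cup X$ and its columns as $J_0\cup Y\cup G$, where $(I_0,J_0)$ is a nonzero minor with deterministic entries, $|X|=|Y|+m$ and $|G|=2m$. Suppose that $Q[a_{ij}]\le p_{ij}\in[\eta,1-\eta]$ on $X\times(Y\cup G)$, and let $\pi$ be the largest product of the $p_{ij}$ along a line of $X\times Y$. Then with probability at least $1-e^{o(n)}\pi$, some nonzero minor contains every row, and every column outside $G$.
\end{proposition}

The basic observation, also used in \cite{TV09,HKS}, is that $\per(I+i,J+j)$ equals $a_{ij}\per(I,J)$ plus a function of the entries lying in the lines of $(I,J)$. This implies the following.

\begin{fact}\label{fact:extend}
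Condition on all entries in the lines of a nonzero minor $(I,J)$, and let $E$ be a set of positions outside these lines. The probability that $\per(I+i,J+j)=0$ for all $(i,j)\in E$ is at most $\prod_{(i,j)\in E}Q[a_{ij}]$.
\end{fact}

\begin{lemma}\label{lem:greedy}
Let $(I,J)$ be a nonzero minor. Let $R_1,\dots,R_a$ be disjoint sets of rows outside $I$, and $C_1,\dots,C_b$ disjoint sets of columns outside $J$, with $b\ge a$ and all $|R_s||C_t|\ge w$. Suppose that $Q[a_{ij}]\le q$ on $(\bigcup R_s)\times(\bigcup C_t)$, and that all other entries are deterministic. Let $u\ge1$ be an integer. With probability at least
\[
1-2^aq^{wu(b-a+u)},
\]
we can extend $(I,J)$ to a nonzero minor by adding at most one line from each $R_s$ and each $C_t$, leaving fewer than $u$ of the sets $R_s$ unused.
\end{lemma}

\begin{proof}
Expose $R_1,\dots,R_a$ in order. At step $s$, extend the current nonzero minor by a row of $R_s$ and a column of an unused $C_t$, if this is possible. If at least $u$ steps fail, then at least $b-a+u$ of the sets $C_t$ are unused throughout. By Fact~\ref{fact:extend}, a step at which this many sets are unused fails with conditional probability at most $q^{w(b-a+u)}$. Take a union bound over the choices of $u$ failing steps.
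\end{proof}

The extension in Lemma~\ref{lem:greedy} depends only on the entries in $(I\cup\bigcup R_s)\times(J\cup\bigcup C_t)$. To pick up the last few rows, we work with many minors at once. Let $K=\lceil\sqrt{\log n}\rceil$ and $r=\lceil\sqrt n\rceil$, and call a set of lines \emph{small} if it has size at most $Kr$. There are only $e^{o(n)}$ small sets.

\begin{lemma}\label{lem:exchange}
Let $X$ be a set of rows and $F$ a set of at least $m/3$ columns. Suppose that $Q[a_{ij}]\le1-\eta$ on $X\times F$, and that all other entries are deterministic. Let $\mc M$ be a family of nonzero minors avoiding $F$, each omitting at most $K$ rows of $X$, such that every small subset of $X$ is contained in some member. Then, except with negligible probability, some member of $\mc M$ extends by rows of $X$ and columns of $F$ to a nonzero minor containing $X$.
\end{lemma}

\begin{proof}
Split $F$ into sets $F_1,\dots,F_K$ of size at least $m/(4K)$, and expose them in order. Let $\mc M_k$ consist of the nonzero minors that omit at most $K-k$ rows of $X$ and arise from a member of $\mc M$ by adding (possibly no) rows of $X$ and columns of $F_1\cup\dots\cup F_k$. We show by induction that, except with negligible probability, every $Z\subseteq X$ with $|Z|\le(K-k)r$ is contained in a member of $\mc M_k$. The case $k=0$ is the hypothesis, and the case $k=K$ is the conclusion.

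Assume the statement for $k-1$, and fix $Z$ with $|Z|\le(K-k)r$. We may assume that no member of $\mc M_{k-1}$ contains $X$. For $t=1,\dots,r$, choose $(I_t,J_t)\in\mc M_{k-1}$ containing $Z\cup\{i_1,\dots,i_{t-1}\}$, and then choose $i_t\in X\setminus I_t$. The rows $i_1,\dots,i_r$ are distinct.

For $j\in F_k$, the quantity $\per(I_t+i_t,J_t+j)$ is a linear form in column $j$, in which $a_{i_tj}$ has a nonzero coefficient. In a generic linear combination of these $r$ forms, all of $a_{i_1j},\dots,a_{i_rj}$ have nonzero coefficients. By Theorem~\ref{thm:kesten}, the $r$ forms all vanish with probability $O(r^{-1/2})\le n^{-1/5}$. The columns of $F_k$ are independent, so the statement fails for $Z$ with probability at most
\[
n^{-m/(20K)}=\exp\bigl(-\Omega(n(\log n)^{1/4})\bigr).
\]
A union bound over $Z$ and $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
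Since $\pi\ge\eta^n$, we may ignore negligible probabilities. We may also take union bounds over small sets.

\step{Step 1: Including a small set of lines.}
Fix $F\subseteq X$ of size $m/2$. Let $Z\subseteq X$ and $Z'\subseteq Y$ be small, and put $X_Z=(X\setminus F)\cup Z$. Starting from $(I_0,J_0)$, go through the lines of $Z\cup Z'$. Add each line that is not yet in the current minor, together with an unused column of $Y$ or row of $X_Z$ that keeps the minor nonzero. Before each attempt, only the lines of the current minor have been exposed. By Fact~\ref{fact:extend}, an attempt fails with probability at most $\pi\eta^{-m/2-2Kr}=e^{o(n)}\pi$.

\step{Step 2: Including all of $Y$.}
Now $X_Z$ has at least $m/2$ more unused lines than $Y$. Apply the transpose of Lemma~\ref{lem:greedy} to these unused lines, taken as singletons, with $u=K$. The failure probability $2^n(1-\eta)^{Km/2}$ is negligible. We obtain a nonzero minor that contains $(I_0,J_0)$, $Z$ and $Z'$, avoids $F\setminus Z$ and $G$, and omits at most $K$ columns of $Y$.

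We may assume that such a minor exists for all $Z,Z'$. For each $Z$, apply the transpose of Lemma~\ref{lem:exchange} to the minors obtained as $Z'$ varies, using the rows $F\setminus Z$, on which these minors do not depend. Thus, for every small $Z\subseteq X$, there is a nonzero minor with column set $J_0\cup Y$ that contains the rows $I_0\cup Z$. It omits exactly $m$ rows of $X$.

\step{Step 3: Including all of $X$.}
The columns of $G$ have not been used so far. Split $G$ into sets $G_0$ and $G_1$ of sizes $3m/2$ and $m/2$. By Lemma~\ref{lem:greedy} with $u=K$, except with negligible probability each minor from Step~2 extends, using columns of $G_0$, to a nonzero minor omitting at most $K$ rows. Finally, apply Lemma~\ref{lem:exchange} to these minors, using the columns of $G_1$.
\end{proof}

\section{Proof of the positive definite bound}

We now prove Theorem~\ref{thm:pd}. The following definition keeps track of merged lines.

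\begin{definition}
A \emph{bundled matrix} is a matrix whose rows and columns are each partitioned into the same number of nonempty sets, called \emph{bundles}. A \emph{transversal} is a minor with exactly one line from each bundle. For a random bundled matrix $B$, let $V(B)$ be the probability that no transversal is nonzero.
\end{definition}

Let
\[
\ell=\lceil\log\log n\rceil,\qquad d_1=\ell^3,\qquad d_2=\lceil\ell\sqrt n\rceil,\qquad s=\lceil\sqrt n/\ell^2\rceil.
\]
These parameters satisfy
\begin{equation}\label{eq:param}
md_1+sd_2=o(n),\qquad\min(d_1^2s^2,\ d_1d_2s,\ d_2^2)\ge\ell^2n.
\end{equation}
Call a bundled matrix \emph{complete} if, among both its rows and its columns, there are $2m$ \emph{medium} bundles of size $d_1$ and $2s$ \emph{large} bundles of size $d_2$, and all other bundles are singletons.

\begin{lemma}\label{lem:end}
Let $p_{ij}$ and $\pi$ be as in Theorem~\ref{thm:pd}. Let $B$ be a complete bundled matrix indexed by all but $o(n)$ of the original lines, with independent entries satisfying $Q[b_{ij}]\le p_{ij}+o(1)$ uniformly. Then $V(B)\le e^{o(n)}\pi$.
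\end{lemma}

\begin{proof}
Let $Y$ be the set of singleton columns, and let $G$ contain one column from each medium column bundle. Let $X$ consist of the singleton rows and one row from each of $m$ medium row bundles. Removing $o(n)$ lines and increasing each $p_{ij}$ by $o(1)$ changes the line products by a factor $e^{o(n)}$. So Proposition~\ref{prop:cover}, with $I_0=J_0=\emptyset$ and $\eta/2$ in place of $\eta$, shows that with probability at least $1-e^{o(n)}\pi$ there is a nonzero minor using all singletons and exactly $m$ medium bundles on each side.

We extend it by four applications of Lemma~\ref{lem:greedy} or its transpose, with bundles as the sets of lines.
\begin{enumerate}
\item Match the unused medium row bundles to the unused medium column bundles, with $u=s$. Fewer than $s$ remain on each side.
\item Match all remaining medium row bundles to large column bundles, with $u=1$.
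\item Match all remaining medium column bundles to large row bundles, with $u=1$.
\item Match the unused large row bundles to the equally many unused large column bundles, with $u=1$.
\end{enumerate}
Each application uses a block of entries on which the earlier choices do not depend. The exponents $wu(b-a+u)$ are at least $d_1^2s^2$, $d_1d_2s$, $d_1d_2s$ and $d_2^2$, respectively. By \eqref{eq:param}, we obtain a nonzero transversal except with negligible probability.
\end{proof}

Next we describe one merge. Let $B$ be a bundled matrix with independent positive definite entries, each vanishing with probability at most $1-\eta/2$. Let $W$ be a row bundle of size $k$, let $F_{\mathrm r}$ be a nonempty set of singleton rows outside $W$, and let $F_{\mathrm c}$ be a set of at least $n/2$ singleton columns. Put
\[
\nu=\lceil n^{1/4}\rceil,\qquad\tau=\frac{\nu-1}{|F_{\mathrm c}|-1}=O(n^{-3/4}).
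\]
To \emph{dilute} an entry is to replace it by zero with probability $\tau$, independently of everything else. For $x\in F_{\mathrm r}$ and $j\in F_{\mathrm c}$, delete column $j$ and dilute the entries in $W\times(F_{\mathrm c}\setminus\{j\})$. From the result we form three bundled matrices: $B^+_{x,j}$ by adding $x$ to the bundle $W$, $B^1_{x,j}$ by deleting $x$, and $B^2_{x,j}$ by deleting $W$. All three have independent positive definite entries.

\begin{lemma}\label{lem:merge}
In this setting,
\[
V(B)\le\max_{j\in F_{\mathrm c}}\prod_{i\in F_{\mathrm r}}\Pr[b_{ij}=0]+\max_{x,j}\Bigl(V(B^+_{x,j})+n^{-k/400}\bigl(V(B^1_{x,j})+V(B^2_{x,j})\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Give each row $i$ a nonzero weight $g_i$ and each column $l$ a nonzero weight $h_l$. For a bundled matrix $M$, let $\widehat M$ be the square matrix indexed by bundles whose $(R,C)$-entry is $\sum_{i\in R,\,l\in C}g_ih_lM_{il}$. Then
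\[
\per(\widehat M)=\sum_{\text{transversals }(I,J)}\per(I,J)\prod_{i\in I}g_i\prod_{l\in J}h_l.
\]
A nonzero polynomial vanishes only on a null set. So, by Fubini's theorem, $\Pr[\per(\widehat M)=0]=V(M)$ for almost all weights. Fix weights for which this holds for each of the finitely many matrices in the statement.

For $i\in W$ and $j\in F_{\mathrm c}$, let $S_{ij}$ be a sum of $\nu$ independent copies of $b_{ij}$, independently for different positions. By the same argument and Theorem~\ref{thm:kesten}, we may also assume that
\begin{equation}\label{eq:heavy}
Q\Bigl[\sum_{i\in W}g_iS_{ij}\Bigr]=\Pr\Bigl[\sum_{i\in W}g_iS_{ij}=0\Bigr]=\prod_{i\in W}\Pr[S_{ij}=0]\le\bigl(O(n^{-1/8})\bigr)^k\quad\text{for all }j\in F_{\mathrm c}.
\end{equation}

\step{Step 1: Concentrating randomness in one column.}
Obtain $B_j$ from $B$ by replacing $b_{ij}$ with $S_{ij}$ for $i\in W$, and diluting $W\times(F_{\mathrm c}\setminus\{j\})$. Condition on the rows outside $W$. Then $\per(\widehat B)$ is a linear form in the entries of $W$. Its characteristic function is $\prod_l\Phi_l$, where $\Phi_l\ge0$ is the product of the factors coming from column $l$. By the choice of $\tau$ and the AM--GM inequality,
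\[
\prod_{l\in F_{\mathrm c}}\Phi_l=\prod_{j\in F_{\mathrm c}}\Bigl(\Phi_j^\nu\prod_{l\in F_{\mathrm c}\setminus\{j\}}\Phi_l^{1-\tau}\Bigr)^{1/|F_{\mathrm c}|}\le\frac1{|F_{\mathrm c}|}\sum_{j\in F_{\mathrm c}}\Phi_j^\nu\prod_{l\in F_{\mathrm c}\setminus\{j\}}\Phi_l^{1-\tau}.
\]
Dilution changes a characteristic function $\varphi\ge0$ into $\tau+(1-\tau)\varphi\ge\varphi^{1-\tau}$. Hence the conditional characteristic function of $\per(\widehat B)$ is at most the average over $j$ of those of $\per(\widehat B_j)$. Applying \eqref{eq:inversion} and removing the conditioning, we find $j\in F_{\mathrm c}$ with
\[
V(B)\le\Pr[\per(\widehat B_j)=0].
\]

\step{Step 2: Erasing most of the column.}
Expose column $j$ of $\widehat B_j$, and write $t_R$ for its entry in row $R$. The event that $t_x=0$ for all $x\in F_{\mathrm r}$ accounts for the first term in the lemma. Otherwise, let $x$ be the first row of $F_{\mathrm r}$ with $t_x\ne0$.

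Consider a row $R$ of $\widehat B_j$ other than $W$ and $x$. Given column $j$ and all the other rows, the permanent is a positive definite variable plus a constant multiple of $t_R$. By \eqref{eq:pd}, replacing $t_R$ by zero cannot decrease the probability that the permanent vanishes. Do this for each such $R$ in turn. Expansion along column $j$ shows that the permanent has become
\[
t_xY+t_WY',\qquad\text{where}\quad Y=\per(\widehat B^1_{x,j}),\quad Y'=\per(\widehat B^2_{x,j}).
\]

\step{Step 3: Applying the inequality for dilates.}
Keep the entries $t_R$ with $R\ne W$ fixed (they determine $x$), and regard $t_W$ as random again. Condition also on the rows other than $W$ and $x$. Then $Y$, $Y'$ and $\lambda=t_W/t_x$ are independent, and $Y,Y'$ are positive definite. By \eqref{eq:heavy}, the factor $O(Q[\lambda]^{1/45})$ in Lemma~\ref{lem:dilate} is at most $n^{-k/400}$. Moreover $Y+Y'=\per(\widehat B^+_{x,j})$, so this permanent vanishes whenever $Y=Y'=0$. Applying Lemma~\ref{lem:dilate} and averaging gives the second term.
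\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pd}]
Conditioning on all rows but one shows that $\per(B)$ is positive definite. So $Q[\per(B)]=V(B)$, where initially every bundle is a singleton. Declare all lines \emph{free}. We try to build the medium and large bundles of a complete matrix, one at a time.

An \emph{attempt} at a row bundle starts by taking a free row as $W$. A line stops being free as soon as it belongs to $W$ or is deleted. In each \emph{step} of the attempt we apply Lemma~\ref{lem:merge}, with $F_{\mathrm r}$ and $F_{\mathrm c}$ the free rows and columns, and branch into the three matrices given by a maximising pair $(x,j)$.
\begin{itemize}
\item In $B^+_{x,j}$ the bundle $W$ has grown. The attempt succeeds if $W$ has the desired size, and continues otherwise.
\item In $B^1_{x,j}$ we delete all but one row of $W$, which cannot decrease $V$. The remaining row is a singleton that is not free. The attempt fails.
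\item In $B^2_{x,j}$ the bundle $W$ has been deleted. The attempt fails.
\end{itemize}
After a failure we begin a new attempt. Column bundles are built in the same way, using the transpose of Lemma~\ref{lem:merge}. We stop when the matrix is complete, or when the failed attempts have used at least $n/\ell$ steps in total.

By \eqref{eq:param}, this defines a ternary tree of depth $o(n)$, which has $e^{o(n)}$ nodes. At every node, all but $o(n)$ lines are free. An entry is diluted only while its row or its column lies in the bundle under construction, so at most $2d_2$ times. Its probability of vanishing therefore increases by at most $2d_2\tau=o(1)$. In particular, the hypotheses of Lemma~\ref{lem:merge} hold throughout.

Expanding the inequality of Lemma~\ref{lem:merge} along the tree bounds $V(B)$ by a sum of $e^{o(n)}$ terms, each with coefficient at most $1$. At an internal node, the first term of the lemma is at most $\eta^{-o(n)}\pi$. A complete leaf contributes at most $e^{o(n)}\pi$, by Lemma~\ref{lem:end}. Finally, an attempt that fails at its $k$-th step has $|W|=k$, so it contributes a factor $n^{-k/400}$ to the coefficient. Every remaining leaf thus has coefficient at most $n^{-n/(400\ell)}$, which is negligible. Since $\pi\ge\eta^n$, the total is at most $e^{o(n)}\pi$.
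\end{proof}

\section{The optimal bound for large atoms}

It remains to prove Theorem~\ref{thm:sharp}. Let $p\ge1/2$. A \emph{$p$-coin} is a random variable $v+w\beta$, where $v$ and $w\ne0$ are constants, $\Pr[\beta=0]=p$ and $\Pr[\beta=1]=1-p$.

Every distribution whose atoms are at most $p$ is a mixture of $p$-coins (see \cite{AGKW} for decompositions of this kind). Indeed, it is a mixture of two-point distributions with both masses in $[1-p,p]$. If there is an atom larger than $1/2$, pair it with a sample from the rest of the distribution. Otherwise, pair the quantiles at $t$ and $t+1/2$, for $t$ uniform in $(0,1/2)$; these are almost surely distinct. Each such two-point distribution is a mixture of two $p$-coins. By conditioning, it therefore suffices to prove Theorem~\ref{thm:sharp} when all entries are $p$-coins.

The next lemma is a variant of the relative anticoncentration inequality of \cite{HKS}, in which the thinned vector is zero with probability at most $p^N$.

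\begin{lemma}\label{lem:thin}
There is $p_0<1$ such that for each $p\in[p_0,1)$ there is an integer $H$ with the following property. Let $\xi$ be a vector of independent $p$-coins, and let $D$ be a set of $N$ coordinates, with $N$ large in terms of $p$. Then there exist
\begin{itemize}
\item an event $\mc A$, depending on $\xi$ and on auxiliary randomness, with $\Pr[\mc A]\le1/6$, and
\item a random vector $U$ supported on $D$, taking finitely many values, with $\Pr[U=0]\le p^N$,
\end{itemize}
such that for every vector $a$ with at least $H$ nonzero coordinates and every $z\in\R$,
\[
\Pr\bigl[\{a\cdot\xi=z\}\setminus\mc A\bigr]\le\tfrac13\Pr[a\cdot U=0].
\]
\end{lemma}

\begin{proof}
Write $\xi_j=v_j+w_j\beta_j$. Let $h$ be a large even absolute constant, let $b=\lfloor1/(1-p)\rfloor$, and choose $p_0\ge1/2$ so that $\log(b+1)\ge8h$ for all $p\ge p_0$.

Take $M=\lfloor N/b\rfloor$ disjoint blocks of $b$ coordinates in $D$. On a block, $\beta$ takes each of the values $0,e_1,\dots,e_b$ with probability at least $(1-p)p^{b-1}$. Using auxiliary randomness, we can therefore declare blocks \emph{active}, independently and each with probability
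\[
(b+1)(1-p)p^{b-1}\ge(1-1/b)^{b-1}\ge1/e,
\]
in such a way that, given the set of active blocks, the blocks remain independent and $\beta$ is uniform on $\{0,e_1,\dots,e_b\}$ on each active block. Let $\mc A$ be the event that fewer than $M/3$ blocks are active. Then $\Pr[\mc A]\le1/6$ for large $N$. Outside $\mc A$, select by a fixed rule $h$ disjoint groups of $\lfloor M/(3h)\rfloor$ active blocks.

Let $U_1$ be a uniformly random standard basis vector indexed by $D$. To define $U_2$, sample the set of active blocks conditioned on the complement of $\mc A$, and choose one of the $h$ groups uniformly. On this group, let $U_2$ be the difference of two conditionally independent copies of $\xi$, and elsewhere let it be zero. Since $\log(1/p)\le2(1-p)\le2/b$, we have
\[
\Pr[U_2=0]=(b+1)^{-\lfloor M/(3h)\rfloor}\le(b+1)^{-N/(4hb)}\le e^{-2N/b}\le p^N.
\]
Let $U$ be $U_1$ or $U_2$ with equal probability. It suffices to bound the probability in the lemma by $\frac16\Pr[a\cdot U_1=0]$ or by $\frac16\Pr[a\cdot U_2=0]$. Let $y$ be the number of zero coordinates of $a$ in $D$, so that $\Pr[a\cdot U_1=0]=y/N$.

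If $y\ge N/2$, then Theorem~\ref{thm:kesten} gives $Q[a\cdot\xi]\le1/12\le y/(6N)$, provided $H$ is large in terms of $p$. If $N^{2/3}\le y<N/2$, it gives $Q[a\cdot\xi]=O(N^{-1/2})\le y/(6N)$.

Suppose that $y<N^{2/3}$, and condition on a set of active blocks for which $\mc A$ fails. Let $X_t$ be the contribution of the $t$-th group to $a\cdot\xi$. It is a sum of $\Omega(N)$ independent block contributions. All but at most $y$ of these are nonconstant, and so have atoms at most $b/(b+1)$. By Theorem~\ref{thm:kesten}, the average $\bar\rho$ of $\rho[X_1],\dots,\rho[X_h]$ is at most $1/4$ for large $N$. At least $h/2$ of the groups have $\rho[X_t]\le2\bar\rho$. Applying Theorem~\ref{thm:kesten} again, the conditional probability that $a\cdot\xi=z$ is at most
\[
\frac{2C\bar\rho}{\sqrt{h/4}}\le\frac{\bar\rho}6,
\]
provided $h\ge(24C)^2$. The expectation of $\bar\rho$, given that $\mc A$ fails, is exactly $\Pr[a\cdot U_2=0]$.
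\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $p_0\ge2^{-1/4}$ and $H$ as in Lemma~\ref{lem:thin}. Among the $n$ columns, fix disjoint sets $G_1,\dots,G_H$ of size $2m$, and call their columns \emph{reserved}. For $T\ge0$ and $\mathbf k\in\{0,\dots,m\}^H$ with sum $|\mathbf k|$, consider $(n-|\mathbf k|)\times n$ matrices of the following form.
\begin{itemize}
\item The first $T$ rows are deterministic, and form a nonzero minor $(I_0,J_0)$ with some $T$ unreserved columns.
\item All other entries are independent $p$-coins.
\end{itemize}
A minor is \emph{admissible} if it uses all rows and omits exactly $k_i$ columns of $G_i$ for each $i$. Let $F(T,\mathbf k)$ be the supremum of the probability that every admissible minor has permanent $z$. The supremum is over all such matrices, and over $z\in\R$ if $\mathbf k=\mathbf 0$; if $\mathbf k\ne\mathbf0$ we take $z=0$. We must show that $F(0,\mathbf0)\le e^{o(n)}p^n$.

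\step{Step 1: A recursive bound.}
We claim that if $T<n/4$ and all $k_i<m$, then
\begin{equation}\label{eq:rec}
F(T,\mathbf k)\le2p^{n-T-2Hm}+\tfrac12F(T+1,\mathbf k)+\sum_{i=1}^HF(T,\mathbf k+e_i).
\end{equation}
Let $\mc E$ be the event in the definition of $F(T,\mathbf k)$. Let $\xi$ be the last row, and let $D$ be the set of $N=n-T-2Hm$ unreserved columns outside $J_0$. Take $\mc A$ and $U$ from Lemma~\ref{lem:thin}, independently of the other rows. Given those rows, the permanents of the admissible minors are linear forms in $\xi$. Call a column \emph{pivotal} if it has a nonzero coefficient in one of these forms. We cover $\mc E$ by three cases.

First, suppose that some $G_i$ has no pivotal column. Delete the last row. Every minor of the remaining matrix that is admissible for $\mathbf k+e_i$ has as its permanent the coefficient of a column of $G_i$ in one of the forms, so all these permanents vanish. This case contributes at most $\sum_iF(T,\mathbf k+e_i)$.

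Second, suppose that $\mc A$ holds. By Fact~\ref{fact:extend}, except with probability $p^N$, the last row and some column of $D$ extend $(I_0,J_0)$ to a nonzero minor. Conditioning on such a last row makes it a further deterministic row. So
\[
\Pr[\mc E\cap\mc A]\le p^N+\tfrac16F(T+1,\mathbf k).
\]

Third, suppose that $\mc A$ fails and there are at least $H$ pivotal columns. Condition on the other rows, and let $a$ be the coefficient vector of a generic linear combination of the forms. Then $a$ is nonzero at every pivotal column, and for each of the finitely many values of $U$ we have $a\cdot U=0$ only if all the forms vanish at $U$. The event $\mc E$ prescribes the value of $a\cdot\xi$. By Lemma~\ref{lem:thin}, this case contributes at most one third of the probability that all admissible minors have permanent zero after $\xi$ is replaced by $U$. Since $U$ is supported on $D$, any nonzero value of $U$ extends $(I_0,J_0)$ to a nonzero minor. The contribution is therefore at most $\frac13(p^N+F(T+1,\mathbf k))$. Adding the three cases gives \eqref{eq:rec}.

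\step{Step 2: The boundary.}
Suppose that $T<n/4$ and $k_i=m$ for some $i$. Delete any $k_{i'}$ columns from $G_{i'}$ for each $i'\ne i$. Let $X$ be the set of random rows, and let $Y$ be the set of remaining columns outside $J_0\cup G_i$. Then $|Y|=|X|-m=n-T-o(n)$. The minor provided by Proposition~\ref{prop:cover}, with $G=G_i$, is admissible. Hence
\begin{equation}\label{eq:boundary}
F(T,\mathbf k)\le e^{o(n)}p^{n-T}.
\end{equation}

\step{Step 3: Iteration.}
Starting from $(0,\mathbf0)$, apply \eqref{eq:rec} until $T\ge n/4$ or some $k_i=m$. Each resulting sequence has at most $n$ moves, and at most $Hm=o(n)$ of them change $\mathbf k$. So there are $e^{o(n)}$ sequences, including their initial segments. A sequence reaching $(T,\mathbf k)$ has coefficient $2^{-T}$. The first term of \eqref{eq:rec} and the bound \eqref{eq:boundary} each contribute at most $2^{-T}e^{o(n)}p^{n-T}\le e^{o(n)}p^n$. A sequence ending with $T\ge n/4$ contributes at most $2^{-n/4}\le p^n$. Thus $F(0,\mathbf0)\le e^{o(n)}p^n$.
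\end{proof}

\end{document}
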